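\documentclass[10pt]{amsart}
\usepackage{enumerate,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\tm}{\tilde{\mathfrak{m}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calE}{\mathcal{E}}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\AV}{AV}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

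\title{Generalized Whittaker Models and Unipotent Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an irreducible smooth representation of a complex semisimple Lie group, with associated variety $\overline{\calO}$. We show that $X$ has a generalized Whittaker model attached to $\calO$, and that the dimension of the space of Whittaker functionals is the multiplicity of $\calO$ in the associated cycle of $X$. This is the analogue for complex groups of a theorem of C.~M{\oe}glin and J.-L.~Waldspurger. As a consequence, the unipotent representations of a birationally rigid orbit are matched bijectively with its admissible orbit data by their embeddings in bundles of twisted symplectic spinors. We also show that the construction proposed for this purpose by W.~Graham and D.~Vogan misses the minimal representations of $G_2$, $F_4$, and $E_8$.
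\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected complex semisimple Lie group, which we may take to be simply connected. An admissible orbit datum for a nilpotent coadjoint orbit $\calO$ amounts to a point $f\in\calO$ and an irreducible representation $\pi$ of the component group of $G_f$. The orbit method predicts a unipotent representation for each such datum. W.~Graham and D.~Vogan proposed to build it from an orbital variety and a bundle of symplectic spinors twisted by $\pi$ \cite{gv}. T.~Pietraho recorded the conjecture that the resulting spaces are the unipotent representations, and tested it by computing their infinitesimal characters for spherical orbits of classical groups \cite{pietraho}.

Unipotent representations have since been defined algebraically \cite{lmm} and shown to be unitary \cite{dm}. The geometric question remains. Can they be realized in spinor bundles made from orbit data, and does the realization determine the datum?

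For the Graham-Vogan spaces the answer is no, already for the minimal orbit (Proposition \ref{prop:gv}). The goal of this paper is to show that the answer is yes for a different bundle. Instead of the spinors of the whole tangent space $T_f\calO$, we use those of its piece $\g_{-1}$ in the Jacobson-Morozov grading. Embeddings of a representation $X$ in the resulting bundles are governed by the space $\Wh_\calO(X)$ of \emph{generalized Whittaker functionals}, which goes back to N.~Kawanaka and, for real groups, H.~Yamashita \cite{yamashita}.

For $p$-adic groups, M{\oe}glin and Waldspurger proved that this space is nonzero when $\calO$ is maximal in the wave front set of $X$, and that its dimension is the corresponding coefficient in the character expansion \cite{mw}. The archimedean analogue is a long-standing problem; see \cite{ggs}. H.~Matumoto proved that $\Wh_\calO(X)$ vanishes unless $\calO$ lies in the associated variety of the annihilator of $X$ \cite{mat1}. The converse is known for the principal orbit, starting with \cite{kostant}, and for general linear groups \cite{ggs}. The closest earlier result is Matumoto's \cite{mat2}, which treats complex groups and certain Richardson orbits. Theta lifting provides further cases \cite{gz}. We know of no earlier result covering all orbits, even for existence. We settle the problem for complex groups, and paraphrase our results as follows.

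\vspace{.1in}
\noindent
{\bf Theorems \ref{thm:main} and \ref{thm:unipotent}.} {\it Let $\calO$ be any nilpotent orbit of a complex semisimple group $G$.
\begin{enumerate}[(i)]
\item If $X$ is a smooth representation of finite length and $\calO$ is open in its associated variety, then
$$\dim \Wh_\calO(X)=\mult_\calO(X).$$
The functor $\Wh_\calO$ is exact on such representations.
\item If $\calO$ is birationally rigid, then each unipotent representation attached to $\calO$ embeds in the sections of the spinor bundle $\calS_\pi$ for exactly one admissible orbit datum $\pi$, with multiplicity one. Every datum occurs for exactly one unipotent representation.
\end{enumerate}}
\vspace{.1in}

Part (i) requires neither unitarity nor any condition on the infinitesimal character. The algebraic Whittaker theory of Harish-Chandra bimodules is well understood through finite $W$-algebras. The difficulty is to produce functionals which are \emph{continuous}. A Whittaker functional satisfies a holomorphic and an antiholomorphic system of equations, and we solve the two in turn. The first turns out to be holonomic on the flag variety, with irregular singularities. Its distribution solutions are then controlled by the Hermitian duality conjectured by M.~Kashiwara and proved by T.~Mochizuki. They form a Whittaker module for the second system, whose size we can compute. Distribution-valued pairings of regular holonomic modules were used earlier to study invariant Hermitian forms \cite{sv}.

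The method relies on the complex structure and says nothing about other real groups. We also do not treat orbits in the boundary of the associated variety.

Section \ref{sec:prelim} describes the two spinor constructions and states the results we quote. Section \ref{sec:regular} opens with an example and then proves (i) under a regularity assumption. Section \ref{sec:unipotent} removes this assumption and turns to unipotent representations.

\section{Preliminaries}\label{sec:prelim}

We first fix our conventions for representations and define the spinor bundles. We then list the facts about $W$-algebras and $\calD$-modules that will be needed.

\subsection{Representations as Bimodules}

By a \emph{representation} of $G$ we mean a smooth admissible Fr\'echet representation of moderate growth and finite length. Fix a maximal compact subgroup $K$. Let $x\mapsto x^*$ be the conjugate-linear anti-involution of $\g$ which equals $-1$ on the Lie algebra of $K$, and put $U=U(\g)$.

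The action of $x\in\g$ on a representation $X$ is the sum of a part linear in $x$ and a part conjugate-linear in $x$. We write it as
$$v\longmapsto xv+vx^*.$$
This makes $X$ a $U$-bimodule whose left action is holomorphic and whose right action is antiholomorphic. The $K$-finite vectors form a Harish-Chandra bimodule $Y$ of finite length. By the Casselman-Wallach theorem \cite{casselman}, $X$ is recovered as the globalization $Y^\infty$. The functor $Y\mapsto Y^\infty$ is an exact equivalence, and morphisms of representations have closed range.

The continuous dual $X'$ is a bimodule via $(\ell u)(v)=\ell(uv)$ and $(u\ell)(v)=\ell(vu)$. We write $\AV(X)=\AV(Y)\subset\g^*$ for the support of $\operatorname{gr}Y$. It is a union of nilpotent orbits.

\begin{definition}
Let $\mathcal{M}_\calO$ be the category of representations $X$ for which $\calO\cap\AV(X)$ is open in $\AV(X)$, possibly empty. For such $X$, let $\mult_\calO(X)=\mult_\calO(Y)$ be the length of $\operatorname{gr}Y$ at the generic point of $\calO$.
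\end{definition}

This category is closed under subquotients, extensions, and tensoring with finite-dimensional representations. The function $\mult_\calO$ is additive on it.

\subsection{Spinors and Whittaker Functionals}

Fix $f\in\calO$. Let $e\in\g$ correspond to $f$ under the Killing form, and include it in an $\mathfrak{sl}_2$-triple. Write $\g=\bigoplus\g_i$ for the resulting grading, with $e\in\g_2$, and $R$ for the centralizer of the triple. Then $R/R^\circ=G_f/G_f^\circ$, so the admissible orbit data at $f$ are the irreducible representations of $R/R^\circ$.

The form $f([x,y])$ is symplectic on $\g_{-1}$. Choose a Lagrangian $\mathfrak{l}\subset\g_{-1}$ and set
$$\m_2=\g_{\le-2},\qquad \m=\mathfrak{l}\oplus\m_2,\qquad \m_1=\g_{\le-1}.$$
Let $M_2\subset M\subset M_1$ be the corresponding groups. The formula
$$\psi(\exp x)=\exp\big(f(x)-\overline{f(x)}\big)$$
defines a unitary character of $M$.

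\begin{definition}
The space of \emph{generalized Whittaker functionals} on $X$ is the space $\Wh_\calO(X)=\Hom_M(X,\psi)$ of continuous $M$-maps.
\end{definition}

Put $\tm=\{x-f(x)\mid x\in\m\}$, and define $\tm_2$ in the same way. Also put $\tm^*=\{x^*+\overline{f(x)}\mid x\in\m\}$. This is the algebra of the same kind as $\tm$ attached to the nilpotent element $-e^*$, which is conjugate to $e$. A functional $\ell\in X'$ lies in $\Wh_\calO(X)$ iff
\begin{equation}\label{eq:two}
\ell\,\tm=0\qquad\text{and}\qquad\tm^*\ell=0.
\end{equation}
Let $H^i(X)$ be the cohomology of $X'$ for the two commuting actions of $\tm$ and $\tm^*$. Then $H^0(X)=\Wh_\calO(X)$, and a short exact sequence of representations gives a long exact sequence of these groups.

Let $\calS$ be the space of smooth vectors in the unitary representation of $M_1$ induced from $\psi$. These are the symplectic spinors of $\g_{-1}$. Since the metaplectic cover splits over a complex symplectic group, $\calS$ is a representation of $R\ltimes M_1$. Evaluation at the identity gives an isomorphism
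\begin{equation}\label{eq:frob}
\Hom_{M_1}(X,\calS)\cong\Wh_\calO(X),
\end{equation}
by Frobenius reciprocity and the Dixmier-Malliavin theorem; see \cite{gz,ggs}. In this way $R$ acts on $\Wh_\calO(X)$.

\begin{definition}
For a finite-dimensional representation $\pi$ of $R$, the \emph{spinor bundle} twisted by $\pi$ is $\calS_\pi=G\times_{RM_1}(\pi\otimes\calS)$.
\end{definition}

A second application of Frobenius reciprocity gives
\begin{equation}\label{eq:bundle}
\Hom_G\big(X,C^\infty(\calS_\pi)\big)\cong\big(\pi\otimes\Wh_\calO(X)\big)^R.
\end{equation}

\subsection{The Graham-Vogan Construction}\label{sub:gv}

We follow the account in \cite[\S2.1]{pietraho}. Let $\calV$ be an orbital variety of $\calO$, with smooth part $\calV^0$ and stabilizer $Q$. The space $Z=G\times_Q\calV^0$ maps to $G/Q$. It also maps to the bundle of Lagrangian subspaces of $T\calO$, by
$$\sigma(g,f)=g\cdot(f,T_f\calV).$$

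An orbit datum $\pi$ defines an equivariant vector bundle $\calV_\pi$ on this bundle of Lagrangians. Its fiber at $(f,L)$ is $\pi$ tensored with a line of half-densities on $L$. The spinors of $T\calO$ twisted by $\pi$ embed in the sections of $\calV_\pi$. One assumes given an equivariant bundle on $G/Q$ and an equivariant isomorphism of its pullback to $Z$ with $\sigma^*\calV_\pi$. The space $V(\calV,\pi)$ consists of the smooth sections on $G/Q$ whose pullback to $Z$ is also the pullback of a spinor.

\subsection{Whittaker Modules}

A left or right $U$-module $N$ is a \emph{Whittaker module} if $\tm$ acts locally nilpotently on it. Let $\Wh(N)$ be the subspace killed by $\tm$. Each statement below holds for both left and right modules, and also with $\tm^*$ in place of $\tm$.

\begin{theorem}[Skryabin, see \cite{gg}]\label{thm:sk}
The functor $\Wh$ is an equivalence from Whittaker modules to modules over a noetherian algebra, the finite $W$-algebra. A Whittaker module $N$ is generated by $\Wh(N)$, and $H^i(\tm,N)=0$ for $i>0$.
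\end{theorem}

For a finitely generated bimodule $Y$ with locally finite adjoint action, set
$$Y^f=Y/\tm Y,\qquad Y_\dagger=(Y/\tm_2Y)^{\ad\m_1}.$$
The first is a right Whittaker module. The second carries the adjoint action of $R$.

\begin{theorem}[\cite{ginzburg}, {\cite[\S3]{losev}}]\label{thm:gi}
The functor $Y\mapsto Y^f$ is exact, and the natural map $Y_\dagger\to\Wh(Y^f)$ is bijective. If $\calO\cap\AV(Y)$ is open in $\AV(Y)$, then $\dim\Wh(Y^f)=\mult_\calO(Y)$.
\end{theorem}

Any such $Y$ has a resolution by bimodules $E\otimes U$, with $E$ a finite-dimensional $\g$-module. These are free over $U(\tm)$, so exactness implies
\begin{equation}\label{eq:tor}
H_i(\tm,Y)=0\qquad\text{for }i>0.
\end{equation}

\begin{theorem}[{\cite[Theorems 1.2.2 and 1.3.1]{losev}}]\label{thm:lo}
A simple Whittaker module $N$ has $\dim\Wh(N)<\infty$ iff the associated variety of $\Ann N$ is $\overline\calO$. Let $I$ be a primitive ideal with this associated variety. There is a finite number $a$ of simple Whittaker modules with annihilator $I$. Their spaces $\Wh(N)$ have a common dimension $d$, and $ad^2=\mult_\calO(U/I)$.
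\end{theorem}

\subsection{Hermitian Duality}

Let $\mathfrak{Db}$ be the sheaf of distributions on a complex manifold. It is a module over both the holomorphic differential operators $\calD$ and the antiholomorphic ones $\overline\calD$. The next theorem was proved for regular holonomic modules by Kashiwara \cite{kashiwara}, who conjectured the general case. The general proof builds on work of C.~Sabbah and on the resolution of turning points by K.~Kedlaya and Mochizuki.

\begin{theorem}[\cite{mochizuki}, {\cite[Chapter 12]{sabbah}}]\label{thm:herm}
Let $\calN$ be a holonomic $\calD$-module. Then $\mathcal{E}xt^i_\calD(\calN,\mathfrak{Db})=0$ for $i>0$, and
$$C(\calN)=\mathcal{H}om_\calD(\calN,\mathfrak{Db})$$
is a holonomic $\overline\calD$-module. The functor $C$ is an exact anti-equivalence. Its inverse is the same construction with $\calD$ and $\overline\calD$ interchanged.
\end{theorem}

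\section{Restriction to Regular Infinitesimal Character}\label{sec:regular}

Write $U_\lambda$ for the quotient of $U$ at an infinitesimal character $\lambda$, and put $P=U_\lambda^\infty$. We will express every representation with right infinitesimal character $\lambda$ in terms of $P$. For regular $\lambda$ this turns \eqref{eq:two} into a problem on the flag variety $\calB$. The following example contains the main idea.

\subsection{Model Example}

Let $G=SL_2$, let $\calO$ be the principal orbit, and let $\lambda$ be the infinitesimal character of the trivial representation. Then $P$ consists of the smooth densities on $\mathbb{P}^1$, and $M$ acts by translations on the affine line. In a suitable coordinate, \eqref{eq:two} reads
$$(\partial_z-1)\ell=0,\qquad(\partial_{\bar z}+1)\ell=0.$$

Consider the first equation alone. On the affine line its solutions have the form $e^{z-\bar z}h(\bar z)$ with $h$ entire. If a solution extends to a distribution on $\mathbb{P}^1$, it is tempered, and Liouville's theorem forces $h$ to be a polynomial. So $\partial_{\bar z}+1$ acts locally nilpotently on the tempered solutions, although we imposed no antiholomorphic condition. Its kernel is the line spanned by $e^{z-\bar z}$.

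In general, Lemma \ref{lem:liouville} replaces Liouville's theorem, and Theorem \ref{thm:herm} guarantees that there are enough solutions.

\subsection{Globalizations}

In this subsection $\lambda$ is arbitrary.

\begin{lemma}\label{lem:glob}
Let $Y$ be a Harish-Chandra bimodule with right infinitesimal character $\lambda$, and let $X=Y^\infty$.
\begin{enumerate}[(i)]
\item We have $X=Y\otimes_UP$, with $G$ acting by $g(y\otimes p)=\Ad(g)y\otimes gp$.
\item For each two-sided ideal $I\subset U_\lambda$, we have $IP=PI$.
\item The cohomology of $X'$ for the right action of $\tm$ is
$$H^q(\tm,X')=\Ext^q_{U_\lambda}(Y^f,P').$$
Here $\Ext$ is taken in right modules, and the equality respects the remaining left action of $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a resolution $F_\bullet\to Y$ with $F_i=E_i\otimes U_\lambda$, where $E_i$ is a finite-dimensional holomorphic representation. Then $F_i^\infty=E_i\otimes P=F_i\otimes_UP$.

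Each differential is given by a $G$-invariant element of $\Hom(E_{i+1},E_i)\otimes U$, with $U$ acting on the left. The same formula defines a continuous $G$-map $E_{i+1}\otimes P\to E_i\otimes P$, which must be the globalization of the differential. Exactness of globalization shows that $F_\bullet\otimes_UP$ is a resolution of $X$. This proves (i).

Applied to $Y=I$, part (i) shows that the image of $I^\infty$ in $P$ is $IP$. The same argument with left and right interchanged shows that this image is $PI$. This proves (ii).

Passing to continuous duals, we obtain a resolution $X'\to\Hom_{U_\lambda}(F_\bullet,P')$. Hence $H^\bullet(\tm,X')$ is computed by applying $\Hom_{U_\lambda}(-,P')$ to the total Chevalley-Eilenberg chain complex $C_\bullet(\tm,F_\bullet)$. This complex consists of free right $U_\lambda$-modules, and by \eqref{eq:tor} it is a resolution of $Y^f$. This proves (iii).
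\end{proof}

\subsection{A Duality for Holonomic Modules}

For the rest of the section, $\lambda$ is regular. Choose a simple Verma module with infinitesimal character $\lambda$. Its algebra of $\g$-finite endomorphisms is $U_\lambda$. Since the Verma module is self-dual, this bimodule is the Harish-Chandra module of a spherical principal series; see \cite{duflo,bg}. Thus $P$ is the space of smooth sections of a line bundle on $\calB$. Its dual $P'$ is the space of global sections of a twisted sheaf of distributions $\mathfrak{Db}_\lambda$.

The right and left actions of $U_\lambda$ on $P'$ come from commuting actions on $\mathfrak{Db}_\lambda$ of holomorphic and antiholomorphic twisted differential operators. A simple Verma module has antidominant parameter, and passing from $P$ to $P'$ changes the sign of the parameter. Both twists are therefore regular and dominant. By \cite{bb}, localization identifies right $U_\lambda$-modules with twisted $\calD$-modules, and left $U_\lambda$-modules with twisted $\overline\calD$-modules. On either side, higher sheaf cohomology vanishes. We call a $U_\lambda$-module \emph{holonomic} if its localization is.

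\begin{definition}
For a right $U_\lambda$-module $N$, let $N^\sharp$ be the left module $\Hom_{U_\lambda}(N,P')$. For a left module $N$, define the right module $N^\sharp$ by the same formula.
\end{definition}

\begin{proposition}\label{prop:dual}
If $N$ is holonomic, then $\Ext^i_{U_\lambda}(N,P')=0$ for $i>0$. The functor $\sharp$ is an exact anti-equivalence between holonomic right modules and holonomic left modules, with $N^{\sharp\sharp}\cong N$. It preserves annihilators.
\end{proposition}

\begin{proof}
Let $\calN$ be the analytified localization of $N$. The twists are locally trivial, so Theorem \ref{thm:herm} applies with $\mathfrak{Db}_\lambda$ in place of $\mathfrak{Db}$. Localize a resolution of $N$ by finitely generated free modules. Since $\mathfrak{Db}_\lambda$ is a fine sheaf, we obtain
$$\Ext^i_{U_\lambda}(N,P')=H^i(\calB,C(\calN)).$$

We claim that $C(\calN)$ has a global good filtration. For untwisted holonomic modules this is a theorem of Malgrange \cite{malgrange}. Our twist becomes trivial after localizing along the complement of a big cell. The module $C(\calN)$ embeds in a finite sum of such localizations, so it is a union of coherent subsheaves, and the claim follows.

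By GAGA, $C(\calN)$ is algebraic, and its analytic and algebraic cohomology agree. Its higher cohomology therefore vanishes, and it is the localization of $N^\sharp$. The same holds with the two sides interchanged. Theorem \ref{thm:herm} now gives every assertion but the last.

Suppose that $NI=0$ for an ideal $I$. For $\phi\in N^\sharp$ and $n\in N$, the functional $\phi(n)$ vanishes on $IP$. By Lemma \ref{lem:glob}(ii) it vanishes on $PI$, so $I\phi=0$. Using the symmetric statement as well, we get
$$\Ann N\subset\Ann N^\sharp\subset\Ann N^{\sharp\sharp}=\Ann N.\qedhere$$
\end{proof}

\subsection{Duals of Whittaker Modules}

From now on, right Whittaker modules are taken with respect to $\tm$ and left ones with respect to $\tm^*$. We need to know that $\sharp$ interchanges the two, and that the modules which concern us are holonomic.

\begin{lemma}\label{lem:liouville}
If $N$ is a finitely generated Whittaker $U_\lambda$-module, then $N^\sharp$ is a Whittaker module.
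\end{lemma}

\begin{proof}
By symmetry, assume that $N$ is a right module. Suppose that $\ell\in P'$ satisfies $\ell\,\tm^k=0$. For $x\in\m$ and $p\in P$, consider the function
$$F(t)=\psi(\exp tx)^{-1}\,\ell(\exp(tx)p),\qquad t\in\C.$$
It satisfies $\partial_t^kF=0$. The character $\psi$ is unitary, $P$ has moderate growth, and $x$ is nilpotent. Hence $|F(t)|\le C_p(1+|t|)^r$ for an integer $r$ independent of $p$.

The Fourier transform of $F$ is supported at the origin, so $F$ is a polynomial in $t$ and $\bar t$ of degree at most $r$. The equation $\partial_{\bar t}^{\,r+1}F(0)=0$, valid for all $p$, says that
$$\big(x^*+\overline{f(x)}\big)^{r+1}\ell=0.$$

Now take $\phi\in N^\sharp$ and apply this to the values of $\phi$ on a finite set of generators of $N$. It follows that every element of $\tm^*$ acts locally nilpotently on $N^\sharp$. By the Poincar\'e-Birkhoff-Witt theorem, $U(\tm^*)\phi$ is finite-dimensional. Engel's theorem completes the proof.
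\end{proof}

\begin{lemma}\label{lem:hol}
A Whittaker $U_\lambda$-module $N$ with $\dim\Wh(N)<\infty$ is holonomic.
\end{lemma}

\begin{proof}
The argument is the same on both sides, and we write it for right modules. We first show that
\begin{equation}\label{eq:finite}
\dim\Ext^i_{U_\lambda}(N_1,N)<\infty
\end{equation}
for every finitely generated Whittaker $U_\lambda$-module $N_1$ and every $i$. By Theorem \ref{thm:sk}, $N_1$ has a resolution by finite sums of copies of $U_\lambda^f$. By \eqref{eq:tor}, we have $\Ext^i_{U_\lambda}(U_\lambda^f,N)=H^i(\tm,N)$. This is $\Wh(N)$ for $i=0$ and is zero otherwise, which gives \eqref{eq:finite}.

Let $\calN$ be the algebraic localization of $N$. It is coherent, and it is $M$-equivariant against the character determined by $f$. By \cite[Theorem 3.3.1]{htt}, a coherent $\calD$-module is holonomic iff its derived fibers at all points are finite-dimensional. This criterion is local, so it applies to twisted modules.

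Fix $b\in\calB$, and let $j$ be the inclusion of the orbit $Mb$. This orbit is an affine space, and the twist is equivariantly trivial on it. If $f$ does not vanish on the stabilizer of $b$ in $\m$, the orbit carries no nonzero equivariant modules, and the fiber at $b$ vanishes.

Otherwise, every equivariant module on $Mb$ is a direct sum of copies of a single rank one exponential connection $\calE$. The de Rham cohomology of an affine space is $\C$. Up to a shift, the fiber of $\calN$ at $b$ is therefore
$$R\Hom_\calD(\calE,j^!\calN)=R\Hom_\calD(j_!\calE,\calN).$$
The adjunction does not require $\calN$ to be holonomic. It follows from the projection formula, since $j_!\calE$ is the dual of $j_*\calE^\vee$.

The embedding $j$ is affine, so $j_!\calE$ is an equivariant holonomic module. Its global sections form a finitely generated Whittaker module $N_1$. By \eqref{eq:finite}, the fiber is finite-dimensional.
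\end{proof}

\begin{proposition}\label{prop:dim}
Let $N$ be a right Whittaker $U_\lambda$-module with $\dim\Wh(N)<\infty$. Then $\dim\Wh(N^\sharp)=\dim\Wh(N)$.
\end{proposition}

\begin{proof}
The module $N$ has finite length and is holonomic. Both $\sharp$ and $\Wh$ are exact, so we may assume that $N$ is simple. Let $I=\Ann N$, which has associated variety $\overline\calO$.

Let $a,d$ be the numbers attached to $I$ by Theorem \ref{thm:lo} for right modules, and let $a',d'$ be those for left modules. All the simple modules being counted are holonomic by Lemma \ref{lem:hol}. By Proposition \ref{prop:dual} and Lemma \ref{lem:liouville}, $\sharp$ is a bijection between the two sets, so $a=a'$. Since
$$ad^2=\mult_\calO(U/I)=a'd'^2,$$
we conclude that $d=d'$.
\end{proof}

\begin{corollary}\label{cor:regular}
Let $X\in\mathcal{M}_\calO$ have a regular right infinitesimal character. Then $H^i(X)=0$ for $i>0$, and $\dim H^0(X)=\mult_\calO(X)$.
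\end{corollary}

\begin{proof}
Write $X=Y^\infty$ and $N=Y^f$. By Theorem \ref{thm:gi}, $\dim\Wh(N)=\mult_\calO(X)$, so $N$ is holonomic. By Lemma \ref{lem:glob}(iii) and Proposition \ref{prop:dual}, $H^q(\tm,X')$ vanishes for $q>0$ and equals $N^\sharp$ for $q=0$. The Hochschild-Serre spectral sequence gives
$$H^i(X)=H^i(\tm^*,N^\sharp).$$
By Lemma \ref{lem:liouville} and Theorem \ref{thm:sk}, this vanishes for $i>0$. For $i=0$ it is $\Wh(N^\sharp)$, whose dimension is given by Proposition \ref{prop:dim}.
\end{proof}

\section{Unipotent Representations}\label{sec:unipotent}

We now remove the regularity assumption. We then determine the action of $R$ on the Whittaker functionals of a unipotent representation, and finish by returning to the Graham-Vogan spaces.

\subsection{The Multiplicity Formula}

\begin{theorem}\label{thm:main}
Let $\calO$ be a nilpotent orbit and let $X\in\mathcal{M}_\calO$. Then $H^i(X)=0$ for $i>0$, and
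$$\dim\Wh_\calO(X)=\mult_\calO(X).$$
In particular, $\Wh_\calO$ is exact on $\mathcal{M}_\calO$.
\end{theorem}

\begin{proof}
Let $E$ be a finite-dimensional antiholomorphic representation of $G$. It has an $M$-stable filtration with trivial one-dimensional quotients. So if $H^i(X)=0$ for all $i>0$, the same is true of $X\otimes E$, and
\begin{equation}\label{eq:tensor}
\dim H^0(X\otimes E)=\dim E\cdot\dim H^0(X).
\end{equation}

By the translation principle \cite{zuckerman}, every irreducible $X$ is a direct summand of some $X_1\otimes E$. Here $X_1$ can be taken irreducible, with regular right infinitesimal character and with $\AV(X_1)=\AV(X)$. Corollary \ref{cor:regular} therefore gives the vanishing statement for irreducible $X$. The long exact sequence extends it to all of $\mathcal{M}_\calO$.

It follows that
$$\delta(X)=\dim H^0(X)-\mult_\calO(X)$$
is additive on the Grothendieck group of $\mathcal{M}_\calO$. It vanishes on irreducible representations with regular right infinitesimal character. By \eqref{eq:tensor}, it satisfies $\delta(X\otimes E)=\dim E\cdot\delta(X)$.

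Let $X$ be irreducible with right infinitesimal character $\mu$, and let $W$ be the Weyl group. Choose an integral weight $\eta$ such that $\mu+w\eta$ is regular for all $w\in W$. Let $E_\eta$ be the virtual antiholomorphic representation which shifts the right parameter by the weights $w\eta$, that is, the one with character $\sum_{w\in W}e^{w\eta}$.

The class of $X$ is a combination of principal series with right infinitesimal character $\mu$. Hence the class of $X\otimes E_\eta$ involves only the right infinitesimal characters $\mu+w\eta$, all of which are regular. Thus $|W|\,\delta(X)=\delta(X\otimes E_\eta)=0$.
\end{proof}

The associated variety of an irreducible representation is the closure of a single orbit. Theorem \ref{thm:main} lets us read off this orbit from the spinor bundles in which the representation occurs.

\begin{corollary}
Let $X$ be irreducible with $\AV(X)=\overline\calO$. Then $X$ embeds in $C^\infty(\calS_\pi)$ for some finite-dimensional irreducible representation $\pi$ of $R$. If it embeds in the sections of a spinor bundle attached to an orbit $\calO'$, then $\calO'\subset\overline\calO$.
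\end{corollary}

\begin{proof}
The space $\Wh_\calO(X)$ is nonzero and finite-dimensional. Take $\pi$ to be an irreducible quotient of its dual and apply \eqref{eq:bundle}. If $\calO'\not\subset\overline\calO$, then $X\in\mathcal{M}_{\calO'}$ and $\mult_{\calO'}(X)=0$, so $\Wh_{\calO'}(X)=0$.
\end{proof}

\subsection{Exhaustion of the Orbit Data}

Let $I$ be a primitive ideal with associated variety $\overline\calO$, and suppose that $A=U/I$ has multiplicity one along $\calO$. By Theorem \ref{thm:main}, $\Wh_\calO(A^\infty)$ is one-dimensional. Let $c$ be the character by which $R$ acts on it.

\begin{proposition}\label{prop:R}
Let $Y$ be a Harish-Chandra bimodule of finite length with $YI=0$. Then $\Wh_\calO(Y^\infty)\cong Y_\dagger^*\otimes c$ as representations of $R$.
\end{proposition}

\begin{proof}
We use the description \eqref{eq:frob} of Whittaker functionals. By Lemma \ref{lem:glob}(i), $Y^\infty=Y\otimes_AA^\infty$. Take $T\in\Hom_{M_1}(Y^\infty,\calS)$, and let $y\in Y$ represent an element of $Y_\dagger$. Define a continuous map
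$$T_y:A^\infty\longrightarrow\calS,\qquad T_y(p)=T(y\otimes p).$$
Since $T$ kills $\tm_2Y^\infty$, this map depends only on the class of $y$ in $Y_\dagger$.

For $x\in\m_1$ we have $[x,y]\in\tm_2Y$, and so
$$T_y(xp)=T(yx\otimes p)=T(xy\otimes p)=x\,T_y(p).$$
The map $T_y$ clearly commutes with the antiholomorphic action of $\m_1$ as well. Hence it is $M_1$-equivariant, and we obtain a linear map
$$\Wh_\calO(Y^\infty)\longrightarrow\Hom\big(Y_\dagger,\Wh_\calO(A^\infty)\big).$$
It is $R$-equivariant by the formula for the action of $G$ in Lemma \ref{lem:glob}(i).

Suppose that $T_y=0$ for all $y$, and let $\ell$ be the functional corresponding to $T$. The right module map $Y^f\to(A^\infty)'$ given by $y\mapsto\ell(y\otimes\cdot\,)$ vanishes on $\Wh(Y^f)$, by Theorem \ref{thm:gi}. This space generates $Y^f$, so $\ell=0$. Our map is therefore injective. Both sides have dimension $\mult_\calO(Y)$, by Theorems \ref{thm:gi} and \ref{thm:main}, so it is bijective.
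\end{proof}

Let $I(\calO)$ be the kernel of the map from $U$ to the canonical quantization of $\C[\calO]$. It is primitive, with associated variety $\overline\calO$ and multiplicity one. Following \cite{lmm}, the \emph{unipotent representations attached to $\calO$} are the irreducible representations whose left and right annihilators equal $I(\calO)$. Proposition \ref{prop:R} applies to all of them, for every orbit.

Now suppose that $\calO$ is birationally rigid, as every rigid orbit is. We need two facts from \cite[Chapters 6 and 7]{lmm}.
\begin{enumerate}[(a)]
\item $H^2(\calO,\C)=0$. Equivalently, the Lie algebra of $R$ has no nonzero $R$-invariant linear functional.
\item The map $Y\mapsto Y_\dagger$ is a bijection from the unipotent bimodules attached to $\calO$ onto the irreducible representations of $R/R^\circ$.
\end{enumerate}

\begin{theorem}\label{thm:unipotent}
Let $\calO$ be birationally rigid. There is a bijection $\pi\mapsto X_\pi$ from the admissible orbit data at $f$ onto the unipotent representations attached to $\calO$, such that
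$$\dim\Hom_G\big(X_\pi,C^\infty(\calS_{\pi'})\big)=\begin{cases}1&\text{if }\pi'\cong\pi,\\0&\text{otherwise.}\end{cases}$$
\end{theorem}

\begin{proof}
The linear and conjugate-linear parts of the differential of $c$ are $R$-invariant. By (a) they vanish, so $c$ is a character of $R/R^\circ$. By (b), for each $\pi$ there is a unique unipotent bimodule $Y$ with $Y_\dagger\cong\pi\otimes c$. Put $X_\pi=Y^\infty$. Proposition \ref{prop:R} gives $\Wh_\calO(X_\pi)\cong\pi^*$, and \eqref{eq:bundle} completes the proof.
\end{proof}

This parametrization differs from that of \cite{lmm} by the single character $c$. We have not determined whether $c$ is always trivial.

\subsection{The Spaces $V(\calV,\pi)$}

Finally, we show that the construction of \S\ref{sub:gv} cannot be used in place of the bundles $\calS_\pi$. Let $G$ be simple and let $\calO$ be the minimal orbit, identified with a subset of $\g$. Its orbital varieties are indexed by the long simple roots \cite{joseph}. The variety $\calV$ indexed by $\alpha$ is the closure in $\calO$ of the Borel orbit of a root vector $e_\alpha$. Its stabilizer is the maximal parabolic $Q$ whose Levi factor omits $\alpha$. Write $\mathfrak{q}$ for the Lie algebra of $Q$ and $\mathfrak{u}$ for its nilradical.

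\begin{proposition}\label{prop:gv}
If $\mathfrak{u}$ is not abelian, then $G$ acts trivially on $V(\calV,\pi)$. In particular, in types $G_2$, $F_4$, and $E_8$ the minimal representation does not occur in any Graham-Vogan space of the minimal orbit.
\end{proposition}

\begin{proof}
Take $f=e_\alpha$, so that $\g=\bigoplus_{|i|\le2}\g_i$ is the grading by the coroot $h_\alpha$ and $\g_2=\C f$. Then $T_f\calO=\C h_\alpha\oplus\g_1\oplus\g_2$. The tangent space $L=T_f\calV=[\mathfrak{q},f]$ is graded, contains $f$, and lies in $\mathfrak{u}$. Hence
$$\g_2\subset L\subset\g_1\oplus\g_2.$$

The center of $\mathfrak{u}$ is $Q$-stable, and $e_\alpha$ generates $\mathfrak{u}$ as a $Q$-module. So $e_\alpha$ is not central, and there is a root $\beta$ of $\mathfrak{u}$ for which $\alpha+\beta$ is a root. As $\alpha$ is long, $\beta(h_\alpha)=-1$. Thus $\xi=e_{-\beta}$ lies in $\g_1$ but not in $\mathfrak{q}$.

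We have $[\xi,f]=0$ and $[\xi,L]\subset\g_2\subset L$. The unipotent group $\exp(\C\xi)$ therefore fixes the point $(f,L)$, and it acts trivially on the fiber of $\calV_\pi$ there.

Regard $s\in V(\calV,\pi)$ as a function on $G$, equivariant on the right under $Q$. Since its pullback to $Z$ comes from a section of $\calV_\pi$, the value $s(g)$ is obtained by evaluating that section at $g\cdot(f,L)$ and translating back by $g^{-1}$. It follows that $s(g\exp t\xi)=s(g)$ for all $g\in G$ and $t\in\C$.

By equivariance, $s$ is right invariant under all $Q$-conjugates of $\exp(\C\xi)$. The subgroup they generate is normalized by $Q$ and by $\exp(\C\xi)$. Since $Q$ is maximal, it is normal in $G$, and so it equals $G$. Hence $s$ is constant. In types $G_2$, $F_4$, and $E_8$, no maximal parabolic has an abelian nilradical, which proves the last assertion.
\end{proof}

The minimal orbit of each of these groups is rigid. By Theorem \ref{thm:unipotent}, its minimal representation does occur, exactly once, in the sections of the untwisted bundle $\calS_1$.

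\end{document}
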